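\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\numberwithin{lem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{The Nonlinear Brenner-Hochster-Koll\'ar and Whitney Problems over the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fefferman and Luli \cite{FL14}, following Fefferman and Koll\'ar \cite{FK}, showed how to decide whether a linear system $\sum_i\phi_if_i=\phi$ has a solution $\phi_1,\ldots,\phi_d$ of class $C^m$. In this paper we drop linearity.

A \underline{system} over $\R^n$ is a set $S\subset\R^n\times\R^d$. Its \underline{fiber} at $x$ is $S_x=\{\zeta\in\R^d:(x,\zeta)\in S\}$. A \underline{solution} is a map $F:\R^n\to\R^d$ with $F(x)\in S_x$ for all $x$. Thus, a semialgebraic system is any Boolean combination of polynomial equations and inequalities in $x$ and $F(x)$.

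\begin{problem}[The Nonlinear Brenner-Hochster-Koll\'ar Problem]\label{p1}
How can we decide whether a semialgebraic system has a $C^m$ solution? Is solvability governed by finitely many polynomial conditions on the coefficients?
\end{problem}

\begin{problem}[Semialgebraic Solutions]\label{p2}
If a semialgebraic system has a $C^m$ solution, must it have a semialgebraic $C^m$ solution?
\end{problem}

For the extension of a function from a set, Problem \ref{p2} was posed by Bierstone and Milman, and for linear equations by Fefferman and Koll\'ar; see \cite{BC}. Fefferman and Luli \cite{FL22} solved both cases over the plane, in the more general setting of bundles. Bierstone and Campesato \cite{BC} treated linear equations on curves, and Bierstone-Campesato-Milman \cite{BCM} treated all dimensions with a loss of derivatives. See Aschenbrenner-Thamrongthanyalak \cite{AT} and Parusi\'nski-Rainer \cite{PR} for low orders of smoothness, and Jiang-Luli \cite{JL} for linear inequalities on the line.

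In these works the fibers are convex, so local solutions can be patched by a partition of unity. The finiteness principle and the Glaeser refinement of \cite{FL14} also depend on convexity. For instance, let $S_x=\{x\}$ for $x$ on the unit circle in $\R^2$, and let $S_x$ be the whole unit circle for all other $x$. This system has smooth solutions near each point, but no continuous global solution.

For formal or analytic solutions of nonlinear equations, the counterpart of Problem \ref{p2} is settled by Artin's approximation theorem \cite{Ar} and its global version \cite{CRS}. A $C^m$ solution, however, may meet the singular locus of $S$ over an arbitrary closed set, and those methods do not apply.

We treat both problems for $n=2$, for all $m\geq1$ and $d\geq1$, with no hypothesis on the fibers. Below, ``definable'' refers to an arbitrary o-minimal expansion of the real field. The reader may take it to mean ``semialgebraic.''

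\begin{thm}\label{T1}
If a definable system over $\R^2$ has a $C^m$ solution, then it has a definable $C^m$ solution.
\end{thm}

\begin{thm}\label{T2}
Let $(S^\lambda)_{\lambda\in\Lambda}$ be a definable family of systems over $\R^2$. Then the set of $\lambda$ for which $S^\lambda$ has a $C^m$ solution is definable.
\end{thm}

Theorem \ref{T2} is a Tarski-Seidenberg theorem for the quantifier ``there exists $F\in C^m(\R^2,\R^d)$.'' Among polynomial systems of given size and degree, the solvable ones are described by finitely many polynomial equations and inequalities in the coefficients.

Here are some special cases of Theorem \ref{T1}, for semialgebraic data on $\R^2$.
\begin{itemize}
\item A map $E\to Y$ that extends to a $C^m$ map $\R^2\to Y$ has a semialgebraic such extension. Both $E\subset\R^2$ and $Y\subset\R^d$ may be singular.
\item A sum of $d$ squares of $C^m$ functions is a sum of $d$ squares of semialgebraic $C^m$ functions.
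\item A map that has a $C^m$ lift through a semialgebraic map has a semialgebraic $C^m$ lift.
\item A system with a $C^m$ solution has one that is real-analytic off a curve and whose $m$-th derivatives are locally H\"older continuous.
\end{itemize}

We sketch the proof. We cut the plane into faces by a finite graph that depends only on $S$. Over a face, the only obstruction to a definable $C^m$ solution turns out to be topological (Section \ref{faces}). Around a point of the graph, we restrict the given solution to small circles. On each circle we replace it by boundedly many definable pieces of comparable $C^m$ norm, joined by paths that retain its homotopy class (Section \ref{circle}). This is our substitute for the finiteness principle. The pieces range over a single definable set, so they and the paths can be continued definably as the radius tends to zero. In Section \ref{main} we join the resulting germs along the graph and fill in the faces.

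The use of o-minimality to estimate derivatives goes back to Gromov \cite{Gr87} and Kurdyka-Paw\l ucki \cite{KP}, and is also central to \cite{FL22}. Patching by spreading a homotopy across a collar is a standard device from the $h$-principle \cite{Gr86}.

We do not prove Theorems \ref{T1} and \ref{T2} for $n\geq3$; see Remark \ref{higher}.

\section{Notation and Definitions}

Fix $m,d\geq1$. ``$C^m$'' means that the derivatives up to order $m$ exist and are continuous; they need not be bounded. We write $\|u\|$ for the supremum of the Euclidean lengths of these derivatives over the domain of $u$. We put $\T=\R/\mathbb{Z}$, and call an object on $\T$ definable if its pullback to $[0,1]$ is definable.

Systems and solutions over subsets of the plane, over intervals, and over $\T$ are defined as above. A \underline{homotopy} of solutions is a continuous map $H(\tau,x)\in S_x$, $0\le\tau\le1$. Its \underline{track} at $x$ is the path $H(\cdot,x)$. A \underline{smooth homotopy} is a definable $C^m$ map $H(\tau,x)\in S_x$, $\tau\in\R$, that is independent of $\tau$ for $\tau\le0$ and for $\tau\geq1$. Smooth homotopies can be reversed and concatenated.

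A collection of sets or maps has \underline{bounded complexity} if all its members belong to one definable family. Constants $C$ depend only on $m$, $d$ and the families involved. We replace the o-minimal structure by the one generated by the given data. Then there is a countable list of definable families such that every definable set belongs to one of them.

We use the following facts from \cite{vdD}. When applied to a whole family, they produce objects of bounded complexity.
\begin{itemize}
\item[(F1)] Definable choice and $C^m$ cell decomposition. Decompositions are cylindrical in the given order of coordinates. A $C^m$ cell is definably $C^m$-diffeomorphic, over its projection to an initial group of coordinates, to the product of that projection with some $\R^k$.
\item[(F2)] If a definable map $g(w,y)$ is continuous in $y$ for each $w$, then it is jointly continuous over each piece of a finite definable partition of the $w$-space.
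\item[(F3)] Hardt's theorem and triangulation. A definable family of sets is \underline{trivial}, i.e., definably homeomorphic to a product, over each piece of a finite definable partition of the base. The trivialization can be made compatible with finitely many definable subsets, such as graphs of sections. In a definable set, every path is homotopic to a definable one with the same endpoints, and a null-homotopic definable loop is definably null-homotopic.
\end{itemize}

We recall two further results.

\begin{thm}[Yomdin-Gromov Parametrization for Paths \cite{Gr87,PW}]\label{YG}
Let $h:[0,1]\to\R^d$ be continuous, definable and of bounded complexity. There is a continuous definable $\varphi:\R\to[0,1]$ of bounded complexity, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, such that $h\circ\varphi$ is $C^m$ and
\[
\|h\circ\varphi-h(0)\|\le C\sup|h-h(0)|.
\]
\end{thm}

The usual statement \cite[\S5]{PW} covers $(0,1)$ by boundedly many maps $\varphi_j:(0,1)\to(0,1)$ with such a bound. To obtain the form above, cut and restrict these maps so that they become increasing homeomorphisms onto consecutive intervals. Precompose each with a fixed increasing polynomial map of $[0,1]$ onto itself whose derivatives of orders $1,\ldots,m$ vanish at the endpoints, and concatenate.

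\begin{thm}[Paw\l ucki \cite{Pa}, after Fernando-Ghiloni \cite{FG}]\label{Paw}
A continuous definable map $h$ on a compact definable set $A$ is a uniform limit of definable $C^m$ maps with values in $h(A)$.
\end{thm}

\section{Regularity in Definable Families}

\begin{lem}\label{joint}
Let $g:W\times\R^l\to\R^d$ be definable, with $g(w,\cdot)\in C^m$ for every $w$. Then $W$ decomposes into $C^m$ cells $\Omega$ such that $g$ is $C^m$ on each $\Omega\times\R^l$.
\end{lem}

\begin{proof}
Take $d=1$. It suffices to show that if $W$ is open and non-empty, then $g$ is $C^m$ on $W'\times\R^l$ for some non-empty open $W'\subset W$. Indeed, the definable set of $w$ such that $g$ is not $C^m$ near every point of $\{w\}\times\R^l$ then has empty interior. We conclude by induction on $\dim W$, identifying each cell with an open set. We may therefore shrink $W$ freely. Write $\partial_i=\partial/\partial w_i$.

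We first note that, for definable $\varphi$, after shrinking $W$,
\begin{equation}\label{lim}
\lim_{s\downarrow0}\varphi(w,s)=0\text{ on }W\quad\Longrightarrow\quad\lim_{s\downarrow0}\partial_i\varphi(w,s)=0\text{ on }W.
\end{equation}
Indeed, we may assume that $\varphi$ is $C^1$ on $W\times(0,s_0)$. The second limit exists in $[-\infty,\infty]$. If it were non-zero on an open set, we would have $\pm\partial_i\varphi\geq c>0$ on a smaller product. Integrating in $w_i$ and letting $s\downarrow0$ gives a contradiction.

Let $m=1$. By (F2), we may assume that $g$ and $\nabla_yg$ are continuous. For a $C^1$ map $y(w)$, the mean value theorem then gives
\begin{equation}\label{chain}
\partial_i[g(w,y(w))]=(\partial_ig)(w,y(w))+\nabla_yg(w,y(w))\cdot\partial_iy(w),
\end{equation}
where each of the first two terms exists if the other does.

Suppose that, for all $w$ in an open set, $\partial_ig$ fails to exist at some $(w,y(w))$. We may take $y(w)$ and $g(w,y(w))$ definable and $C^1$, contradicting \eqref{chain}. So we may assume that $\partial_ig$ exists everywhere.

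Suppose next that $\partial_ig(w,\cdot)$ is discontinuous at $y(w)$ for all $w$ in an open set. Choose a definable $y(w,s)\to y(w)$ along which $\partial_ig(w,\cdot)$ stays away from its value at $y(w)$. Apply \eqref{lim} to $y(w,s)-y(w)$ and to $g(w,y(w,s))-g(w,y(w))$. This again contradicts \eqref{chain}. Hence, by (F2), $\partial_ig$ is continuous after shrinking, and $g$ is $C^1$.

For $m>1$, we may now assume that $\partial_y^\beta g$ is $C^1$ for all $|\beta|<m$. By Schwarz's theorem on mixed derivatives, every first partial derivative of $g$ is then $C^{m-1}$ in $y$. Induction on $m$ completes the proof.
\end{proof}

\begin{lem}\label{bound}
Let $I$ be an interval, and let $k:I\times\R\to\R^d$ be definable and of bounded complexity, with $k(s,\cdot)\in C^m$ for all $s$. There is a finite set $E$ of bounded cardinality such that $k$ is $C^m$ on $(I\setminus E)\times\R$, and
\[
|\partial_s^a\partial_\tau^bk(s,\tau)|\le C\delta^{-a}\sup_{|s'-s|<\delta}\big\|k(s',\cdot)|_{[0,1]}\big\|
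\]
whenever $(s-\delta,s+\delta)\subset I\setminus E$, $\tau\in[0,1]$ and $a+b\le m$.
\end{lem}

\begin{proof}
The first assertion is Lemma \ref{joint}. We prove the estimate by induction on $a$, the case $a=0$ being trivial. If $\varphi'$ is monotone on $(s-\delta,s+\delta)$, then on one side of $s$ it keeps the sign of $\varphi'(s)$ and is no smaller in absolute value. Hence
\begin{equation}\label{mono}
|\varphi'(s)|\le2\delta^{-1}\sup_{|s'-s|<\delta}|\varphi(s')|.
\end{equation}
Let $h$ be a component of $\partial_s^{a-1}\partial_\tau^bk$. Choose definably a point $\tau(s)\in[0,1]$ at which $|\partial_sh(s,\cdot)|$ is largest. Enlarge $E$ so that $\tau(s)$ and $h(s,\tau(s))$ are $C^1$, with monotone derivatives, on each interval of $I\setminus E$. We have
\[
(\partial_sh)(s,\tau(s))=\frac{d}{ds}h(s,\tau(s))-(\partial_\tau h)(s,\tau(s))\,\tau'(s).
\]
Now apply \eqref{mono} with $\delta/2$, together with the inductive bounds for $h$ and $\partial_\tau h$.
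\end{proof}

Taking $\delta=s/2$, we obtain, uniformly in $\tau\in[0,1]$ as $s\downarrow0$,
\begin{equation}\label{flat}
\big\|k(s,\cdot)|_{[0,1]}\big\|=o(s^m)\quad\Longrightarrow\quad\partial_s^a\partial_\tau^bk=o(s^{m-a})\quad(a+b\le m).
\end{equation}
Lemma \ref{bound} and \eqref{flat} apply in particular to functions of $s$ alone.

\section{Solutions over the Faces}\label{faces}

We begin with germs of $C^m$ solutions of a system $S$ over an interval. Let $u,g$ be two such germs at a point $a$. A \underline{$\kappa$-bridge} from $u$ to $g$ consists of a point $q$ with $0<|q-a|<\kappa$, and a path in $S_q$ from $u(q)$ to $g(q)$ that stays within distance $\kappa|q-a|^m$ of $u(q)$. We say that $u$ is \underline{linked} to $g$ if, for each $\kappa>0$, every $q\neq a$ close enough to $a$ carries a $\kappa$-bridge.

This relation is preserved by $C^m$ changes of the variable, by adding a $C^m$ function to the unknown, and by multiplying the unknown by a non-zero constant.

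\begin{lem}\label{germs}
Let $(S^p)_{p\in\Pi}$ be a definable family of systems over $(-1,1)$. There are a definable set $W\subset\Pi\times\R^k$ and definable families $g_w\in C^m(\R,\R^d)$, $\eta(w)\in(0,1)$, indexed by $w\in W$, with the following properties.
\begin{enumerate}
\item[(i)] If $w$ lies over $p$, then $g_w(y)\in S^p_y$ for $|y|<\eta(w)$.
\item[(ii)] Every germ at $0$ of a $C^m$ solution of $S^p$, definable or not, is linked to $g_w$ for some $w$ over $p$.
\item[(iii)] $W$ decomposes into $C^m$ cells $\Omega$ such that $\eta$ is continuous on $\Omega$ and $g_w(y)$ is $C^m$ on $\Omega\times\R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be a germ as in (ii), with Taylor polynomial $P$ of degree $m$. Consider $y>0$, and put
\[
T=\{(\varepsilon,y,\zeta):\zeta\in S^p_y,\ |\zeta-P(y)|<\varepsilon y^m\}.
\]
By (F3), $T$ is trivial over a region $0<\varepsilon<\varepsilon_0$, $0<y<\rho(\varepsilon)$. We may take $\rho$ continuous and strictly increasing, with $\rho(0+)=0$. We restrict $T$ to this region.

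Let $h$ be a continuous solution with $h-P=o(y^m)$. For fixed $\varepsilon$ and small $y$, the points $(\varepsilon,y,h(y))$ lie in one component $T(h)$ of $T$. It does not depend on $\varepsilon$, since we may increase $\varepsilon$ without leaving $T$.

Choose a definable continuous section $g$ of $T(u)$ over the curve $y=\rho(\varepsilon)/2$, and regard it as a function of $y$. Then $g-P=o(y^m)$ and $T(g)=T(u)$. By triviality, for each $\varepsilon$ and all small $y$, the points $u(y)$ and $g(y)$ are joined by a path in the fiber of $T$ over $(\varepsilon,y)$.

Do the same for $y<0$, and put $g(0)=u(0)$. By \eqref{flat}, $g$ is $C^m$ near $0$, and $u$ is linked to $g$. Extend the germ $g$ to $\R$ by means of a cutoff. Since $T$ depends only on $(p,P)$, the function $g$ has bounded complexity. This gives (i) and (ii), and (iii) follows from Lemma \ref{joint}.
\end{proof}

\begin{lem}\label{linked}
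Two linked definable germs $g,g'$ of bounded complexity are joined by a germ of a smooth homotopy of bounded complexity.
\end{lem}

\begin{proof}
Let the germs be at $0$. For small $y\ne0$, let $\varepsilon(y)$ be $|y|$ plus the infimum of all $\varepsilon$ such that $g(y)$ and $g'(y)$ can be joined in $S_y$ within distance $\varepsilon|y|^m$ of $g(y)$. By (F3), $\varepsilon(y)$ is definable, and such paths for $\varepsilon=\varepsilon(y)$ can be chosen definably. Moreover, $\varepsilon(y)\to0$.

Reparametrize the paths by Theorem \ref{YG}. They take the form $g(y)+k(y,\tau)$, with $\|k(y,\cdot)\|=o(|y|^m)$. By \eqref{flat}, $k$ is $C^m$ across $y=0$ when we set $k(0,\cdot)=0$.
\end{proof}

\begin{lem}[Filling Lemma]\label{fill}
Let $(S^\lambda)$ be a definable family of systems over $\R^2$. There is a definable family of closed sets $\Sigma_0^\lambda\subset\R^2$, of dimension at most $1$, such that the following holds.

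Let $U\subset\R^2\setminus\Sigma_0^\lambda$ be a definable open set homeomorphic to a disc. Let $G$ be a definable $C^m$ solution of $S^\lambda$ on the complement in $U$ of a compact set. Suppose $G$ agrees, outside a compact subset of $U$, with a continuous solution on $U$. Then $G$ agrees, outside a compact subset of $U$, with a definable $C^m$ solution on $U$.
\end{lem}

\begin{proof}
We suppress $\lambda$. In Step 1, all decompositions have $\lambda$ as their first coordinates, and all choices are definable in $\lambda$.

\emph{Step 1: Standard solutions.} Let $e=(0,1)$. Apply Lemma \ref{germs} to the systems $y\mapsto S_{x+ye}$, with parameter $x\in\R^2$. For each cell $\Omega$ whose projection to $\R^2$ is open, choose a definable $C^m$ section $x\mapsto w(x)$ of that projection. Then
\[
\sigma(x)=g_{w(x)}(0)
\]
is a definable $C^m$ solution on the projection. Do the same with $e=(1,0)$. We call these finitely many solutions \underline{standard}. We put in $\Sigma_0$ the boundaries of the projections of all the cells $\Omega$.

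Decompose $\R^2$ into cells over which $S$ is trivial, compatibly with the graphs of the standard solutions, and add their boundaries to $\Sigma_0$. Over an open cell, $S$ is a product with a definable set $Y$, and the standard solutions correspond to finitely many points of $Y$. Finitely many definable paths generate all homotopy classes of paths between these points, since $Y$ has the homotopy type of a finite complex.

Each generator gives a path in every $S_x$. Reparametrize it by Theorem \ref{YG}, definably in $x$. By Lemma \ref{joint}, the result is a smooth homotopy off a closed nowhere dense set, which we add to $\Sigma_0$. Thus, on any $U$ as in the statement:
\begin{itemize}
\item[($*$)] for $x\in U$ and standard solutions $\sigma,\sigma'$ on $U$, every path in $S_x$ from $\sigma(x)$ to $\sigma'(x)$ is homotopic to the track of a smooth homotopy from $\sigma$ to $\sigma'$ defined on all of $U$.
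\end{itemize}

\emph{Step 2: Near all but finitely many points of its domain, $G$ is smoothly homotopic to a standard solution.} Let $e=(0,1)$. The germ $y\mapsto G(x+ye)$ is linked to some $g_w$. Since $x\notin\Sigma_0$, the cell $\Omega$ containing $w$ has open projection. We concatenate three homotopies of germs.

Lemma \ref{linked} joins our germ to $g_w$. A definable $C^m$ path in the fiber of $\Omega$ over $x$ joins $g_w$ to $g_{w(x)}$. Finally,
\[
(\tau,y)\longmapsto g_{w(x+\tau ye)}\big((1-\tau)y\big)\in S_{x+ye}
\]
is $C^m$, and joins $g_{w(x)}$ to the germ $\sigma(x+ye)$.

After reparametrizing $\tau$, we have a smooth homotopy $H_x(\tau,y)$, $|y|<\eta'(x)$, of bounded complexity. Choose it definably in $x$, and extend it to all $y$ by a cutoff. By Lemma \ref{joint}, the domain of $G$ decomposes into cells on which $H$ is jointly $C^m$, $\eta'$ is continuous, and $\sigma$ does not change.

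If $x$ lies outside finitely many vertical lines, then its cell contains the graph of a definable $C^m$ function $\psi$ passing through $x$. For $x'$ near $x$, the map
\[
(\tau,x')\longmapsto H_{(x_1',\psi(x_1'))}\big(\tau,x_2'-\psi(x_1')\big)
\]
is a smooth homotopy from $G$ to $\sigma$. The same argument with $e=(1,0)$ works outside finitely many horizontal lines. Only finitely many points lie on lines of both kinds.

\emph{Step 3: Patching.} Let $F$ be the given continuous solution. Choose a definable $C^m$ Jordan curve $\Gamma\subset U$ that encloses the exceptional points of Step 2 and a compact set outside which $G=F$. The set $U$ is contractible, and $S$ is trivial over it. Hence Step 2 implies that there is a homotopy $\beta$ on $U$ from $F$ to a standard solution $\sigma$.

By Step 2 and ($*$), near each point of $\Gamma$ there is a smooth homotopy from $G$ to $\sigma$ whose track at that point is homotopic to the track of $\beta$. By triviality, the same is true of the tracks at nearby points.

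Take definable $C^m$ coordinates $(\rho,\theta)\in(-1,1)\times\T$ on a thin neighborhood of $\Gamma$. We obtain such homotopies $H_i$ on sets $(-1,1)\times J_i$, where the open arcs $J_i$ cover $\T$ and only consecutive ones meet. Let $O_i=(-1,1)\times(J_i\cap J_{i+1})$.

For $x\in O_i$, the tracks of $H_i$ and $H_{i+1}$ are homotopic. So there is a continuous definable map $h:\R^2\to S_x$ such that
\begin{gather*}
h(s,\tau)=H_i(\tau,x)\ \ (s\le0),\qquad h(s,\tau)=H_{i+1}(\tau,x)\ \ (s\geq1),\\
h(s,\tau)=G(x)\ \ (\tau\le0),\qquad h(s,\tau)=\sigma(x)\ \ (\tau\geq1).
\end{gather*}
It is $C^m$ outside $[0,1]^2$. Apply Theorem \ref{Paw} to $(\mathrm{id},h)$ on $[-2,3]^2$. We obtain a definable $C^m$ map $c$ with $|c-\mathrm{id}|<1/10$ and $h\circ c\in C^m$. Let $0\le\chi\le1$ be a definable $C^m$ cutoff, equal to $1$ on $[-\frac12,\frac32]^2$ and supported in $[-1,2]^2$. Then
\[
h_x=h\circ\big(\chi c+(1-\chi)\mathrm{id}\big)
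\]
is a definable $C^m$ map into $S_x$, and it has the values displayed above outside $[-1,2]^2$.

For each family in our countable list, the set of $x\in O_i$ for which it contains such an $h_x$ is definable. These sets cover $O_i$. By Baire's theorem, definable choice and Lemma \ref{joint}, there is a dense open set $O_i'\subset O_i$ near each point of which $h_x(s,\tau)$ can be chosen definable and $C^m$ in $(x,s,\tau)$.

Some circle $\rho=\rho_0$ meets every $O_i'$. On a thin annulus around it, we pass from $H_i$ to $H_{i+1}$ by means of $h_x(s(\theta),\tau)$, where $s(\theta)$ runs from $-2$ to $3$ along a short arc in $O_i'$. After rescaling $\tau$, this is a smooth homotopy $H$ from $G$ to $\sigma$ on the whole annulus.

The required solution equals $G$ outside the annulus and $\sigma$ inside it. On the annulus it equals $H(\tau(\rho),x)$, where $\tau(\rho)$ is affine and runs from $-1$ at the outer boundary to $2$ at the inner one.
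\end{proof}

\section{Finiteness Principle on the Circle}\label{circle}

Our first lemma is combinatorial. Suppose that for each $z\in[0,1]$ we are given a set $B(z)\subset\R\setminus\{z\}$ with at most $L$ points. No assumption is made on how $B(z)$ depends on $z$.

A \underline{$K$-chain} on a compact interval $I\subset[0,1]$ is a subdivision $a_0<\dots<a_N$ of $I$, with $N\le K$, together with \underline{tags} $z_1,\ldots,z_N\in[0,1]$, such that the following hold.
\begin{itemize}
\item[(C1)] For $\theta\in[a_{i-1},a_i]$, we have $|\theta-z_i|\le K\dist(\theta,B(z_i))$ and $|\theta-z_i|\le K|I|$.
\item[(C2)] For $0<i<N$, we have $0<\max\{|a_i-z_i|,|a_i-z_{i+1}|\}\le Kd_i$, where
\[
d_i=\min\{|a_i-z_i|,\ |a_i-z_{i+1}|,\ a_i-a_{i-1},\ a_{i+1}-a_i\}.
\]
\end{itemize}

\begin{lem}\label{chains}
There is a $K$-chain on $[0,1]$, with $K$ depending only on $L$.
\end{lem}

\begin{proof}
We first show how to splice chains. Suppose we have $K$-chains on $I'$ and $I''$, where the endpoints of $I'$ do not exceed the corresponding endpoints of $I''$. Let $J\subset I'\cap I''$ be an interval such that all tags of pieces meeting $J$ lie within $K|J|$ of $J$.

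Choose $a\in J$ at distance at least $|J|/(10K+10)$ from all division points and tags of both chains. Keep the first chain to the left of $a$ and the second to the right. Condition (C1) persists, and (C2) holds at $a$ with a constant depending on $K$. If $a'$ is a division point adjacent to $a$, and $z$ is the tag between them, then
\[
|a'-z|\le|a'-a|+(K+1)|J|\le C(K)|a'-a|.
\]
Hence (C2) holds at $a'$ as well. We have a chain on $I'\cup I''$ whose constant depends only on $K$.

Write $cI$ for the concentric dilate of $I$. Say that $I$ has level $\le l$ if $\#(B(z)\cap2I)\le l$ for all $z\in I$. We prove by induction that such an $I$ has a $K_l$-chain, with $K_l$ depending only on $l$. For $l=0$, any single tag $z\in I$ works.

Let $l\geq1$. Call a subinterval $J\subset I$ \emph{full} if $\#(B(z)\cap2J)=l$ for some $z\in J$. Since $2J\subset2I$, subintervals that are not full have level $\le l-1$. So we may assume that $I$ is full.

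We claim that, for some full $J$, the interval $I\cap10J$ has a chain whose constant depends only on $l$. Put $J_1=I$. As long as possible, choose a full interval $J_{k+1}\subset I\cap10J_k$ of length $|J_k|/2$.
\begin{itemize}
\item Suppose the process stops at $J$. Then $I\cap10J$ is a union of at most $40$ intervals of length $|J|/2$ and level $\le l-1$, with consecutive overlaps of length at least $|J|/4$. We splice their chains.
\item Suppose it does not stop. Then the $J_k$ converge to a point $z_\infty\in I$, which lies within $10|J_k|$ of the center of $J_k$. Since $\dist(z_\infty,B(z_\infty))>0$, the single tag $z_\infty$ gives a $15$-chain on $I\cap10J_k$ for large $k$.
\end{itemize}
This proves the claim.

Let $z\in J$ witness that $J$ is full. Since $I$ has level $\le l$, the set $B(z)$ has no point in $2I\setminus2J$. Hence $|\theta-z|\le3\dist(\theta,B(z))$ for $\theta\in I\setminus4J$. On the closure of each component of $I\setminus4J$ that extends beyond $10J$, the single tag $z$ therefore gives a $3$-chain. We splice these to the chain on $I\cap10J$, along overlaps of length $3|J|$.
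\end{proof}

Now let $S$ be a definable system over $\T$. A \underline{frame} of size $M>0$ consists of the following definable data, indexed cyclically.
\begin{itemize}
\item Disjoint closed arcs $I_1,\ldots,I_N$ of positive length, in cyclic order, with $N\geq2$.
\item $C^m$ solutions $\sigma_i$ with $\|\sigma_i\|\le M$, defined from the left end of $I_{i-1}$ to the right end of $I_i$.
\item Sets $Y_i\subset\R^d$ with points $y_i^0,y_i^1\in Y_i$, and continuous maps $\Theta_i:I_i\times Y_i\to\R^d$ such that
\begin{gather*}
\Theta_i(\theta,y)\in S_\theta,\qquad|\Theta_i(\theta,y)-\sigma_i(\theta)|\le M|I_i|^m,\\
\Theta_i(\cdot,y_i^0)=\sigma_i,\qquad\Theta_i(\cdot,y_i^1)=\sigma_{i+1}.
\end{gather*}
\end{itemize}
A choice of \underline{connecting paths} $\ell=(\ell_i)$, where $\ell_i$ is a path in $Y_i$ from $y_i^0$ to $y_i^1$, determines a continuous solution $u^\ell$ on $\T$. It equals $\sigma_i$ between $I_{i-1}$ and $I_i$. On $I_i$ it equals $\Theta_i(\theta,\ell_i(s))$, where $s\in[0,1]$ is the increasing affine coordinate of $\theta$.

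\begin{lem}\label{smooth}
Suppose a frame of size $M$ and its connecting paths are definable and of bounded complexity. Then the paths have continuous definable reparametrizations of bounded complexity, with the same endpoints, for which $u^\ell$ is $C^m$ and $\|u^\ell\|\le CM$.
\end{lem}

\begin{proof}
For $\theta\in I_i$ with coordinate $s$, apply Theorem \ref{YG} to the path $\Theta_i(\theta,\ell_i(\cdot))$. We obtain a definable $\varphi(s,\tau)$ such that
\[
k(s,\tau)=\Theta_i\big(\theta,\ell_i(\varphi(s,\tau))\big)-\sigma_i(\theta)
\]
satisfies $\|k(s,\cdot)\|\le CM|I_i|^m$. By (F2) and Lemma \ref{bound}, there is an interval $[s_0,s_0+c]\subset(0,1)$, with $c\geq1/C$, near which $\varphi$ is continuous and $k$ is $C^m$ with norm at most $CM|I_i|^m$.

Replace $\ell_i(s)$ by $\ell_i(\varphi(s,(s-s_0)/c))$. Then $u^\ell=\sigma_i+k(s,(s-s_0)/c)$ on $I_i$. This equals $\sigma_i$ for $s\le s_0$ and $\sigma_{i+1}$ for $s\geq s_0+c$, and it is $C^m$. Each derivative in $\theta$ costs a factor $C/|I_i|$, so $\|u^\ell\|\le CM$.
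\end{proof}

\begin{lem}[Finiteness Principle]\label{finite}
Let $S$ be a definable system over $\T$ of bounded complexity. Let $u$ be any $C^m$ solution with $\|u\|\le\varepsilon$, where $\varepsilon>0$. Let $A\subset\T$ be a set of bounded cardinality, with at least two points. For $a\in A$, suppose the germ of $u$ at $a$ is linked to a definable germ $g_a$ of bounded complexity. Then there exist $\kappa>0$ and a frame of size $C\varepsilon$ with the following properties.
\begin{enumerate}
\item[(i)] The frame has bounded complexity, independently of $u$.
\item[(ii)] The arcs $I_i$ avoid $A$, and near each $a\in A$ the corresponding $\sigma_i$ equals $g_a$.
\item[(iii)] Suppose one $\kappa$-bridge from $u$ to $g_a$ is given on each side of each $a\in A$. Then there are connecting paths $\ell$ and a homotopy from $u$ to $u^\ell$ that has the given bridges as tracks.
\end{enumerate}
\end{lem}

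No bound is asserted for the complexity of the connecting paths.

\begin{proof}
Assume $0\in A$, and lift $S$, $u$, $A$ to the interval $(-1,2)$. For $z\in[0,1]$, let $P_z$ be the Taylor polynomial of $u$ of degree $m$ at $z$, and put
\[
T_z=\{(\theta,\zeta)\in S:|\zeta-P_z(\theta)|\le3\varepsilon|\theta-z|^m\}.
\]
Note that $|u(\theta)-P_z(\theta)|\le2\varepsilon|\theta-z|^m$. For $z\notin A$, Lemma \ref{germs} provides a germ $g_z$ of bounded complexity to which $u$ is linked at $z$.

The set $T_z$ is trivial over the intervals complementary to boundedly many points. Over each such interval, choose a definable section in the component containing the graph of $u$. At the excluded points, use the value of $u$. Finally, replace this section by $g_z$ on a small neighborhood of $z$. We obtain a definable section $\sigma_z$ of $T_z$, of bounded complexity, such that
\begin{equation}\label{comp}
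\sigma_z(\theta)\text{ and }u(\theta)\text{ can be joined in the fiber of }T_z\text{ at every }\theta.
\end{equation}
Near $z$, this holds because the germs are linked.

Let $B(z)$ consist of the following points, with $z$ removed: the excluded points above, the points of Lemma \ref{bound} for $\sigma_z-P_z$, the points of $A$, and $-1,2$. Take a $K$-chain on $[0,1]$ from Lemma \ref{chains}, and write $\sigma_i=\sigma_{z_i}$.

By (C1), a piece containing a point $a\in A$ has tag $a$. By (C2), no interior division point lies in $A$. In particular, the first and last pieces have tags $0$ and $1$, and they fit together on $\T$.

For each interior division point, let $V_i$ be the closed interval with center $a_i$ and radius $d_i/(3K)$. These intervals are disjoint. On the enlarged piece $V_{i-1}\cup[a_{i-1},a_i]\cup V_i$, we have $|\theta-z_i|\le2K\dist(\theta,B(z_i))$. Also $z_i\notin V_i$, so $V_i$ avoids $A$. Lemma \ref{bound}, with $\delta=|\theta-z_i|/(2K)$, gives
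\[
|(\sigma_i-P_{z_i})^{(j)}(\theta)|\le C\varepsilon|\theta-z_i|^{m-j}\qquad(j\le m,\ \theta\ne z_i).
\]
Since $\sigma_i=g_{z_i}$ near $z_i$, it follows that $\sigma_i$ is $C^m$ on the enlarged piece, with $\|\sigma_i\|\le C\varepsilon$.

Over $V_i$, the fibers of $T_{z_i}$ and $T_{z_{i+1}}$ both contain $u(\theta)$. By (C2), their union has diameter at most $C\varepsilon d_i^m$. By (F3), there is a closed interval $I_i\subset V_i$ of length at least $d_i/C$ over which $T_{z_i}\cup T_{z_{i+1}}$ is trivial, compatibly with the graphs of $\sigma_i$ and $\sigma_{i+1}$. The trivialization provides $Y_i$ and $\Theta_i$. We have constructed a frame satisfying (i) and (ii).

To prove (iii), note that $T_{z_i}$ is trivial over each component of the enlarged piece with $z_i$ removed. Two maps from an interval into the same path component of a space are homotopic, and the track at one point may be prescribed. By \eqref{comp}, we obtain homotopies from $u$ to $\sigma_i$ inside $T_{z_i}$ over these components. If $z_i\in A$, we prescribe the given bridges, which lie in $T_{z_i}$ when $\kappa$ is small.

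The fibers of $T_{z_i}$ shrink to the point $u(z_i)$ as $\theta\to z_i$. Hence these homotopies extend continuously across $z_i$, with constant track there. We use them outside the interiors of the arcs $I_i$.

On $I_i$, the solution $u$ and the tracks at the two endpoints map three sides of the square $I_i\times[0,1]$ into $Y_i$. Together they form a path from $y_i^0$ to $y_i^1$. Take this path as $\ell_i$, and use it on the fourth side. The map then extends over the square, which completes the homotopy.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{main}

Let $(S^\lambda)$ be a definable family of systems over $\R^2$. We will partition the parameter set into finitely many cells $\Lambda$, each with the following property:
\begin{itemize}
\item[(P)] If $S^{\lambda_0}$ has a $C^m$ solution for one $\lambda_0\in\Lambda$, then $S^\lambda$ has a definable $C^m$ solution for every $\lambda\in\Lambda$.
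\end{itemize}
This proves both theorems. The partition is refined finitely many times in Steps 1 and 2, before any solution is given.

\medskip
\emph{Step 1: The graph.} Decompose the $(\lambda,x)$-space into pieces over which the family is trivial. We work on the sphere $\R^2\cup\{\infty\}$. Apply Hardt's theorem over $\lambda$, compatibly with these pieces, with $\Sigma_0^\lambda$ from Lemma \ref{fill}, and with $\infty$. Then triangulate one fiber.

Over each cell $\Lambda$, we obtain a continuous definable family of triangulations. Their $1$-skeleta $\Sigma^\lambda$ contain $\Sigma^\lambda_0$ and have $\infty$ as a vertex. We add vertices so that each open edge is a $C^m$ graph over an interval of a coordinate axis. Each face $f$ is an open disc bounded by a Jordan curve. The family is trivial over $\{(\lambda,x):x\in f^\lambda\}$, with fiber $Y_f$, say. We denote the projection to $Y_f$ by $\pi_f$.

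For a vertex $v$, put $\rho_v(x)=|x-v|$, or $\rho_\infty(x)=1/|x|$. Consider an edge with endpoints $v,v'$. By monotonicity, $\rho_v$ has non-zero derivative along the edge near $v$, and likewise for $\rho_{v'}$. Patching these functions, we obtain a definable $C^m$ function $t$ near the edge that maps the edge diffeomorphically onto $(0,1)$. It equals $\rho_v$ where $t$ is near $0$, and $1-\rho_{v'}$ where $t$ is near $1$.

Together with a suitably rescaled defining function $y$ of the edge, $t$ gives a definable $C^m$ chart $(t,y)\in(0,1)\times(-1,1)$. It meets $\Sigma^\lambda$ only in the edge $y=0$. We call the curves $t=\mathrm{const}$ \underline{transversals}. The construction is definable in $\lambda$, and we may assume by (F2) that it is continuous in $\lambda$.

For each point $v\in\Sigma^\lambda$, we define polar coordinates
\[
\Phi_v(r,\theta)=\psi_v(r\gamma(\theta)),\qquad\theta\in\T,
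\]
where $\psi_v$ is a chart centered at $v$ and $\gamma$ is a definable regular $C^m$ parametrization of a convex curve around $0$.
\begin{itemize}
\item If $v$ is a vertex, $\gamma$ is the unit circle, and $\psi_v$ is a translation, or the inversion if $v=\infty$.
\item If $v$ lies on an open edge, $\psi_v$ is the edge chart, translated to $v$. We take $\gamma$ in $[-1,1]^2$, containing vertical segments through $(\pm1,0)$.
\end{itemize}
For $r$ below a definable positive bound, the curve $\Phi_v(r,\cdot)$ meets $\Sigma^\lambda$ in points $p_1,\ldots,p_k$, one on each branch of $\Sigma^\lambda$ at $v$. Here $k\geq2$. Near each $p_j$, the curve runs along a transversal.

For each edge, apply Lemma \ref{germs} to the systems on its transversals, with parameter $(\lambda,t)$. For a resulting cell $\Omega$ and a face $f$ adjacent to the edge, put
\[
\Omega^f=\{(w,y):w\in\Omega,\ 0<|y|<\eta(w),\ y\text{ on the side of }f\}.
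\]
This set is contractible. Evaluating $g_w$ at $y$ and applying $\pi_f$ gives a continuous map $\Omega^f\to Y_f$.

\medskip
\emph{Step 2: The space of frames.} For an $\R^d$-valued polynomial $P$ of degree at most $m$, consider the system over $\T$ given by
\begin{equation}\label{resc}
\big\{(\theta,\zeta):P(r\gamma(\theta))+r^m\zeta\in S^\lambda_{\Phi_v(r,\theta)}\big\}.
\end{equation}
We require $P(0)\in S^\lambda_v$ if $v\neq\infty$, and $P=0$ if $v=\infty$. A parameter $w_j$ over $(\lambda,p_j)$ determines, through $g_{w_j}$, a germ of a solution of \eqref{resc} at the angle corresponding to $p_j$.

These systems and germs have bounded complexity. Hence the frames that Lemma \ref{finite} produces for them lie in one definable family. For each vertex and each edge, let $X$ be the definable set of tuples
\[
\xi=(\lambda,v,P,r,M,w_1,\ldots,w_k,\mathfrak{F}).
\]
Here $v$ is the vertex, or a point of the edge specified by its coordinate $t$. The entry $\mathfrak{F}$ is the parameter of a frame in this family, of size $M$ for \eqref{resc}, that satisfies Lemma \ref{finite}(ii) for the germs given by the $w_j$.

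By (F1)--(F3), $X$ decomposes into cells on each of which:
\begin{itemize}
\item the number of arcs is constant, and the arcs, the $\sigma_i$ and the $\Theta_i$ are continuous in all variables;
\item the crossing angles are continuous, and the frame agrees with the germs on neighborhoods of these angles of continuous positive radius;
\item each family $(Y_i,y_i^0,y_i^1)$ is trivial;
\item each $w_j$ stays in a single cell $\Omega$.
\end{itemize}
Call a fiber of a cell over $(\lambda,v,P)$ \underline{deep} if it contains tuples with $r+M$ arbitrarily small. For $v=\infty$, we only ask that $r$ be arbitrarily small. Refine the decomposition of the $(\lambda,v,P)$-space so that, in each cell, either all non-empty fibers are deep or none is. In the first case we call the cell deep.

Finally, refine the partition in $\lambda$ so that all cells of all the sets $X$, and all cells $\Omega$, lie over its cells. Fix one such cell $\Lambda$.

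\medskip
\emph{Step 3: A covering of the graph.} Let $F$ be a $C^m$ solution of $S^{\lambda_0}$, with $\lambda_0\in\Lambda$. For each point $p$ of an open edge, fix $w_p$ such that the germ of $F$ on the transversal at $p$ is linked to $g_{w_p}$.

Let $v\in\Sigma^{\lambda_0}$. Let $P$ be the Taylor polynomial of $F\circ\psi_v$ at $0$, or $P=0$ if $v=\infty$. Then
\[
u_r(\theta)=r^{-m}\big[F(\Phi_v(r,\theta))-P(r\gamma(\theta))\big]
\]
solves \eqref{resc}. If $v\ne\infty$, Taylor's theorem gives $\|u_r\|\to0$ as $r\to0$.

Apply Lemma \ref{finite} with $\varepsilon=\|u_r\|+r$ and the germs given by $w_{p_1},\ldots,w_{p_k}$. We obtain $\xi_v(r)\in X$, whose entry $M$ tends to $0$ with $r$ if $v\ne\infty$. There are finitely many cells. Therefore there is $r_v>0$ such that
\begin{equation}\label{deep}
\xi_v(r)\text{ lies in a deep cell for \emph{every} }r<r_v.
\end{equation}

We now use a covering argument due to McGrotty \cite{McG}. Identify an edge with $(0,1)$. Let $D$ be the set of $s\in(0,\frac12)$ such that $[\frac12-s,\frac12+s]$ is a finite union of non-overlapping intervals $[v-r,v+r]$ with $r<r_v$. We claim that $(0,\frac12)\setminus D$ is countable.

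Let $s_0$ be the supremum of all $s\le\frac12$ for which $(0,s)\setminus D$ is countable. Clearly $s_0>0$. Suppose $s_0<\frac12$. For small $h$, if $s_0-h\in D$ then $s_0+h\in D$, since we may add the two intervals of radius $h$ centered at $\frac12\pm s_0$. This contradicts the definition of $s_0$, and proves the claim.

We can therefore choose a small $\rho$, less than $r_v$ for every vertex $v$, such that on every edge $[\rho,1-\rho]$ is such a union. We call the vertices and the midpoints of these intervals \underline{centers}. Each center $v$ comes with a radius $r<r_v$, equal to $\rho$ for a vertex. Thus it comes with a curve $\Gamma_v=\Phi_v(r,\T)$ and a tuple $\xi_v=\xi_v(r)$. By \eqref{deep}, this tuple lies in a deep cell $\mathcal{C}_v$.

The centers divide the edges into \underline{segments}. On a segment $s$ with ends $v,v'$, the curves $\Gamma_v$ and $\Gamma_{v'}$ meet the graph at the same point $p$, and both run along the transversal near $p$. Both tuples contain the same entry $w_p$. Let $\Omega_s$ be its cell.

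On each side of each such $p$, choose one bridge from $F$ to $g_{w_p}$ that is small enough for both applications of Lemma \ref{finite}. For every center, choose connecting paths by part (iii) of that lemma.

\medskip
\emph{Step 4: The loop of a face.} Let $v_1,\ldots,v_N$ be the centers on the boundary of a face $f$, in cyclic order. Let $s_i$ be the segment from $v_i$ to $v_{i+1}$.

A \underline{marked path} at $v_i$ is a path in $Y_f$, together with a point of $\Omega_{s_{i-1}}^f$ and a point of $\Omega_{s_i}^f$ that map to its initial and final points. Given a marked path at every $v_i$, we join the marks within the sets $\Omega_{s_i}^f$ and obtain a loop in $Y_f$. These sets are contractible. Hence the free homotopy class of the loop is well defined, and it is unchanged when the marked paths are deformed continuously.

A tuple $\xi\in\mathcal{C}_{v_i}$ with connecting paths $\ell$ gives a marked path at $v_i$, as follows. Take the solution $P(r\gamma)+r^mu^\ell$ on the arc of the curve $\Phi_v(r,\cdot)$ lying in $f^\lambda$. Cut it off near its two ends, where it agrees with the germs $g_{w_j}$, and apply $\pi_f$. Moving the cuts deforms the marked path.

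For the tuples $\xi_{v_i}$, we cut at the bridges. By Lemma \ref{finite}(iii), each path is then homotopic to the path that goes back along one bridge, follows $F$ along the arc, and crosses the next bridge. Consecutive bridges cancel. The loop is therefore freely homotopic to the image of a closed curve in $f^{\lambda_0}$ under $F$ and $\pi_f$. Since the face is simply connected,
\begin{equation}\label{null}
\text{the loop of every face is null-homotopic.}
\end{equation}

Use the trivializations of $(Y_i,y_i^0,y_i^1)$ to carry the connecting paths over the whole cell $\mathcal{C}_v$, after replacing them by homotopic definable paths. The marked paths vary continuously along paths in the cell. Since cells are path-connected, \eqref{null} holds for any choice of one tuple from each $\mathcal{C}_v$. It also holds after the connecting paths are reparametrized.

\medskip
\emph{Step 5: The definable solution.} Let $\lambda\in\Lambda$. On each edge, the decomposition of the $(\lambda,t)$-space consists of graphs and bands over $\Lambda$. So we can move the centers to $\Sigma^\lambda$, keeping their order and keeping each in its cell of that decomposition. We retain the notation $v$, $\mathcal{C}_v$, $s$, $\Omega_s$.

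For each center $v$ there is a $P$ such that the fiber of $\mathcal{C}_v$ over $(\lambda,v,P)$ is non-empty, hence deep. Choose a definable curve $\xi(r)$ in this fiber, parametrized by its entry $r\downarrow0$, with $M\to0$ if $v\neq\infty$.

Along this curve, the frames and their connecting paths form a definable family. Reparametrize the paths by Lemma \ref{smooth}, definably in $r$. We obtain a definable family $\tilde u_r$ of $C^m$ solutions of \eqref{resc}, with $\|\tilde u_r\|\le CM$. Put
\[
G_v(\Phi_v(r,\theta))=P(r\gamma(\theta))+r^m\tilde u_r(\theta).
\]
By Lemma \ref{joint}, $G_v$ is a definable $C^m$ solution on a punctured neighborhood of $v$.

Suppose $v\ne\infty$. By \eqref{flat}, $\partial_r^a\partial_\theta^b(r^m\tilde u_r)=o(r^{m-a})$ for $a+b\le m$. In the chart $\psi_v$, the functions $r$ and $\theta$ are $C^m$ off the origin and homogeneous of degrees $1$ and $0$. Hence the derivatives of $r^m\tilde u_r$ of order $j\le m$ in this chart are $o(r^{m-j})$. Thus $G_v$ extends as a $C^m$ solution across $v$, with value $P(0)\in S^\lambda_v$.

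Next, consider a segment $s$. Near each of its ends $v$, we have
\[
G_v(t,y)=g_{w(t)}(y)
\]
on a neighborhood of the segment, where $w(t)$ is a definable $C^m$ section of $\Omega_s$ over $(\lambda,t)$. The fiber of $\Omega_s$ over $\lambda$ is a $C^m$ cell. Its projection to the $t$-axis is connected, so it contains all of $s$. By (F1), the two partial sections, after shrinking their domains, extend to one definable $C^m$ section $w(t)$ over $s$. By Lemma \ref{germs}, $g_{w(t)}(y)$ is a definable $C^m$ solution near $s$.

Together with the $G_v$, these define a definable $C^m$ solution $G$ on a neighborhood of $\Sigma^\lambda$ in the sphere, with $\infty$ removed.

Finally, let $f$ be a face. Form a closed curve in $f^\lambda$ from arcs of small radius around the centers and from curves running close to the segments. It can be made uniformly close to a parametrization of $\partial f^\lambda$. So it generates the fundamental group of a collar of $\partial f^\lambda$ in $f^\lambda$ on which $G$ is defined.

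Its image under $G$ and $\pi_f$ is the loop of Step 4 for the tuples $\xi(r)$. By \eqref{null}, $G$ agrees near $\partial f^\lambda$ with a continuous solution on $f^\lambda$. By Lemma \ref{fill}, it agrees near $\partial f^\lambda$ with a definable $C^m$ solution on $f^\lambda$.

Filling in all the faces, we obtain a definable $C^m$ solution of $S^\lambda$ on $\R^2$. This proves (P), and with it Theorems \ref{T1} and \ref{T2}. \qed

\section{Problem \ref{p1} over the Plane}

Theorem \ref{T2} answers the second question of Problem \ref{p1} for $n=2$. For the first question, we have the following.

\begin{cor}\label{re}
There is an algorithm that takes $m$ and a semialgebraic system over $\R^2$ with rational coefficients, and halts if and only if the system has a $C^m$ solution. When it halts, it returns a semialgebraic $C^m$ solution.
\end{cor}

\begin{proof}
For each $N$, the existence of a $C^m$ solution whose graph is described by $N$ polynomials of degree at most $N$ is a first-order statement about the real field. Decide these statements in turn by Tarski's algorithm. When one is true, compute algebraic coefficients that witness it. By Theorem \ref{T1}, this happens exactly when a $C^m$ solution exists.
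\end{proof}

\begin{remark}
A standard use of the word problem shows that one cannot ask the algorithm to halt on unsolvable systems too. By the Novikov-Boone theorem and polynomial approximation, there is $h\in\mathbb{Q}[\zeta_1,\ldots,\zeta_5]$ such that the fundamental group of some component $V$ of $\{h>0\}$ has unsolvable word problem. From a word, one computes a polynomial map $Q:\R^2\to\R^5$ whose restriction to the unit circle is a loop in $V$ representing it. The equation
\[
h\big(Q(x)+(1-|x|^2)(\phi_1,\ldots,\phi_5)\big)\,\phi_6^2=1
\]
has a $C^m$ solution on $\R^2$ if and only if this loop is contractible in $V$. Thus, the polynomial conditions of Theorem \ref{T2} exist for each size and degree, but cannot be computed from them.
\end{remark}

\begin{remark}\label{higher}
The restriction $n=2$ enters chiefly through Lemma \ref{finite}. For $n\geq3$, the same approach would need a version of that lemma on the sphere $S^{n-1}$, as well as a Filling Lemma that accounts for higher homotopy groups. We have not proved these, and Problems \ref{p1} and \ref{p2} for general nonlinear systems remain open in those dimensions.
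\end{remark}

\end{document}
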